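# Weak solutions of the compressible Navier–Stokes equations with anisotropic or power-law viscosity

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct finite-energy weak solutions of the isentropic compressible Navier–Stokes equations on the torus, for large data and arbitrary time intervals, for two classes of viscous stress. The first is an arbitrary bounded, measurable, coercive viscosity tensor, with $\gamma>d/2$ and no smallness of the anisotropy. The second is an arbitrary monotone stress of growth $r$, with $\gamma>1$ and $r>\min\{d,\,1+2d\gamma/((d+2)\gamma-d)\}$. In the plane this covers every shear-thickening power law.

## 1. Introduction

Let $d\ge2$, $\mathbb T=(\mathbb R/2\pi\mathbb Z)^d$, $0<T<\infty$, $Q=(0,T)\times\mathbb T$ and $\gamma>1$. We study
$$\partial_t\rho+\operatorname{div}(\rho u)=0,\qquad \partial_t(\rho u)+\operatorname{div}(\rho u\otimes u)+\nabla\rho^\gamma=\operatorname{div}S(t,x,\nabla u).\tag{1.1}$$
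The stress $S:Q\times\mathbb R^{d\times d}\to\mathbb R^{d\times d}$ is measurable in $(t,x)$, which we suppress, and continuous in the last variable. For some $c_0>0$ it satisfies
$$|S(\xi)|\le C(1+|\xi|^{r-1}),\qquad S(\xi):\xi\ge c_0|\xi^{\rm sym}|^r-C,\qquad (S(\xi)-S(\zeta)):(\xi-\zeta)\ge0.\tag{1.2}$$
The data satisfy $0\le\rho_0\in L^\gamma$, $\rho_0\not\equiv0$, $m_0=0$ on $\{\rho_0=0\}$, and
$$E_0:=\int_{\mathbb T}\Big(\frac{|m_0|^2}{2\rho_0}+\frac{\rho_0^\gamma}{\gamma-1}\Big)<\infty .$$
Write $m=\rho u$, $p=\rho^\gamma$ and $E=\frac12\rho|u|^2+p/(\gamma-1)$.

A *finite-energy weak solution* is a distributional solution of (1.1) with the following properties:

- $0\le\rho\in C_w([0,T];L^\gamma)$, $m\in C_w([0,T];L^{2\gamma/(\gamma+1)})$, $u\in L^r(0,T;W^{1,r})$, and $(\rho,m)(0)=(\rho_0,m_0)$.
- $\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u$ for all $b\in C^1([0,\infty))$ with $b'$ compactly supported.
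- $\int_{\mathbb T}E(t)+\int_0^t\!\int_{\mathbb T}S(\nabla u):\nabla u\le E_0$ for a.e. $t$.

**Theorem.** *Assume (1.2) and one of the following:*

- **(A)** *$r=2$, $S=\mathbb A(t,x)\xi$ is linear in $\xi$, and $\gamma>d/2$;*
- **(B)** *$r>d$;*
- **(C)** *$r>1+\dfrac{2d\gamma}{(d+2)\gamma-d}$.*

*Then (1.1) has a finite-energy weak solution for all data as above.*

With $Du=(\nabla u)^{\rm sym}$, cases (B) and (C) include the power law
$$S=\mu_0|Du|^{r-2}Du+\lambda_0|\operatorname{div}u|^{r-2}(\operatorname{div}u)I,\qquad\mu_0>0,\ \lambda_0\ge0.\tag{1.3}$$
For $d=2$ the theorem covers (1.3) for all $r\ge2$ and $\gamma>1$. For $d=3$ it covers all $\gamma>1$ and $r>\min\{3,(11\gamma-3)/(5\gamma-3)\}$. This threshold tends to Ladyzhenskaya's exponent $11/5$ as $\gamma\to\infty$.

### Previous results

For isotropic Newtonian stress, existence is due to Lions [2] and, for $\gamma>d/2$, to Feireisl, Novotný and Petzeltová [3]. For constant isotropic viscosity and $d=3$, recent preprints reach $\gamma>4/3$ [4] and $\gamma>9/8$ [5]. We do not improve these isotropic results.

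*Anisotropic stress.* To my knowledge the best large-data result is that of Bresch and Jabin [6]. They treat $S=A(t)\nabla u+\lambda_0(\operatorname{div}u)I$ on the torus. They require $A(t)$ to be close to a multiple of the identity, and $\gamma>\frac d2\big(1+\frac1d+\sqrt{1+d^{-2}}\big)$, which is about $3.58$ for $d=3$. They allow more general pressures than we do. Bresch and Burtea treat the system without inertia [7], the steady system [8], and small-energy solutions [9]. The general evolutionary problem is stated as open in [7].

*Nonlinear stress.* Large-data solutions in several dimensions were known when the stress forces $\operatorname{div}u$ to be exponentially integrable (Mamontov [10]) or bounded (Feireisl, Liao and Málek [11]). Zhikov and Pastukhova [12] announced a result for power laws, but their treatment of the energy flux $Su$ has a gap; see [11, 13]. Burtea and Szlenk [13] solve the steady problem and state (1.1) with (1.3) as open. Later work treats one dimension and the semi-stationary system [14, 15].

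Dissipative solutions, which allow defect terms, are constructed in [16, 17]. The linear pressure law is studied in [18].

### What is new

Case (A) removes the smallness of the anisotropy and all regularity of the coefficients. It also lowers the exponent to $\gamma>d/2$. Cases (B) and (C) solve the power-law problem in the stated range, with the constitutive law holding a.e., including in vacuum. We do not treat boundaries, other pressure laws, or nonlinear stresses below these thresholds.

### Method and credits

Roubíček [1] constructs Eulerian viscoelastic flows with a fixed higher-order viscosity. We take the first idea below from that paper; the second has an analogue there.

1. The kinetic energy is convex in $(\rho,m)$. This controls the inertial term in Minty's argument without any information on $\partial_tu$. We localize this in Lemma 2 and Proposition 11.
2. A nonlinear function of the state is transported as an independent unknown, and the constraint is recovered afterwards. In [1] the constraint is $J=\det F$. Here it is $\bar p=\rho^\gamma$, where $\bar p$ is the weak limit of the pressure.

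Higher-order viscosity serves only as our first approximation and is then removed.

The equation for $\bar p$ contains one unknown term: the covariance $c$ of the pressure and $\operatorname{div}u$. We show that $c$ is integrable even when $p\operatorname{div}u$ is not known to be, that $c\ge0$, and that $c\geq 0$ forces $\bar p=\rho^\gamma$. Lemma 9 deals with the flux $Su$.

Taking a $\gamma$-th root in the pressure equation goes back to [12] and [7]. Lemma 5 is a form of Lions's effective flux identity. Lemma 6 replaces Feireisl's bound on density oscillations [3]; compare the Young-measure version in [5]. The use of positivity in Proposition 11 is in the spirit of [19].

## 2. Tools

Integrals without a domain are over $Q$, and $L^aX=L^a(0,T;X)$. We write $\mathcal M$ for the maximal operator in $x$ and $\operatorname{avg}_B$ for the average over a ball $B$. The kernel $\eta_h$ is the standard mollifier in $x$, with profile $\eta=C\exp(-1/(1-|x|^2))$. Note that $|\nabla\eta|\le C\eta^{3/4}$.

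Fix a smooth concave $T_1$ with $T_1(y)=y$ for $y\le1$ and $T_1(y)=2$ for $y\ge3$. Put $T_k(y)=kT_1(y/k)$.

We use the DiPerna–Lions lemma [20]. Suppose $y\in L^\infty$, $u\in L^1W^{1,1}$, $f\in L^1$, and $\partial_ty+\operatorname{div}(yu)=f$ with datum $y_0$. Then for $H\in C^1$,
$$\partial_tH(y)+\operatorname{div}(H(y)u)=(H(y)-yH'(y))\operatorname{div}u+H'(y)f,$$
with datum $H(y_0)$.

### Exponents

In case (C) we may assume $r\le d$. Note that $r>2$ in (B) and (C). Put
$$\mu=\frac{\gamma+1}{2\gamma},\qquad q_0=\frac1{1-\mu}=2\gamma'.$$
Fix a finite $q>\max\{r,q_0\}$ and $s\in(1,r']$ such that
$$\vartheta:=\frac1r-\frac1q<\frac1d,\qquad \mu+\frac sr\le1+\vartheta,\qquad\begin{cases}s<1+1/d&\text{in (A), (B)},\\ s=r'&\text{in (C)}.\end{cases}\tag{2.1}$$

In (A) and (B) the hypotheses allow $q>q_0$ with $\vartheta<1/d$. The middle inequality is then strict at $s=1$, so any $s$ close to $1$ works.

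Condition (C) reads $1/(r-1)<1-\mu+1/d$. So there we take $\vartheta$ close to $1/d$, and $q>q_0$ follows from the middle inequality.

In all cases $s<2\le r$, the embedding $W^{1,r}\subset L^q$ is compact, and $W^{1,1/(s-1)}\subset L^{q_0}$.

### Multipliers

Let $K$ be a Fourier multiplier from real scalar functions to real vector fields. Assume its symbol is smooth away from $0$, homogeneous of degree $-1$, and set to zero at $0$. Then $K:L^P\to W^{1,P}$ is bounded for $1<P<\infty$. Put
$$[u,K]b=(u\cdot\nabla)Kb-K\operatorname{div}(bu).$$

**Lemma 1.** *(a) The set $\{[u,K]b:\|u\|_{W^{1,r}}\le1,\ \|b\|_\infty\le1\}$ is precompact in $L^{q_0}$.*

*(b) Let $\varphi\in C_c^\infty(Q)$, let $g_n$ be bounded in $L^\infty(Q)$, and let $g_n(t)\rightharpoonup0$ for a.e. $t$. Then $\varphi\nabla Kg_n-\nabla K(\varphi g_n)\to0$ in $L^P(Q)$ for all $P<\infty$.*

*Proof.* The commutator of $\nabla K$ with $e^{ik\cdot x}$ is $e^{ik\cdot x}$ times a multiplier whose symbol tends to zero at infinity. It is compact on $L^2$ and bounded on every $L^P$, $1<P<\infty$. Hence it is compact from $L^\infty$ to every such $L^P$.

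Now approximate $u$ and $\varphi(t)$ by trigonometric polynomials. For (a), use $\|[u,K]b\|_{q_0}\le C\|u\|_q\|b\|_\infty$ and the compact embedding. For (b), use dominated convergence in $t$. ∎

Suppose $\partial_tm+\operatorname{div}(m\otimes u)=\operatorname{div}\Sigma+f_0$ and $\partial_tb+\operatorname{div}(bu)=f$. For $\varphi\in C_c^\infty(Q)$, test the first equation with $\varphi K(\eta_h*b)$ and let $h\to0$. This gives
$$\int\varphi\,\Sigma:\nabla Kb=\int\varphi\, m\cdot\big(Kf+[u,K]b\big)+\int\big(m\,\partial_t\varphi+(m\otimes u-\Sigma)\nabla\varphi+\varphi f_0\big)\cdot Kb.\tag{2.2}$$
In every use below the factors lie in dual Lebesgue spaces, which justifies the limit.

### The kinetic energy

**Lemma 2.** *Let $r>2$ and $\max\{r,q_0\}\le q<\infty$ be any exponents with $W^{1,r}\subset L^q$. Put*
$$Y=L^{r/(r-2)}L^\omega,\qquad 1/\omega=1-1/r-1/q.$$
*Let $0\le\rho\in C_wL^\gamma$, $u\in L^rW^{1,r}$, $m=\rho u\in C_wL^{q_0'}\cap Y$ and $a\in Y$ satisfy*
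$$\partial_t\rho+\operatorname{div}m=-a,\qquad\partial_tm+\operatorname{div}(m\otimes u)=F-au.$$
*Assume $F$ is a finite sum of terms $F_i\in L^{r_i'}X_i^*$, where $X_i$ is a reflexive Sobolev space, $1<r_i<\infty$, and $u\in L^{r_i}X_i$. Then, in distributions,*
$$\partial_t\big(\tfrac12\rho|u|^2\big)+\operatorname{div}\big(\tfrac12\rho|u|^2u\big)+\tfrac12a|u|^2=F\cdot u.$$

*Proof.* Let $\varphi=\varphi(x)\ge0$ be smooth and put $k(t)=\frac12\int_{\mathbb T}\varphi\rho|u|^2$. By convexity of $|m|^2/(2\rho)$, for a.e. $t,t'$,
$$k(t')-k(t)\ge\int_{\mathbb T}\varphi\Big[(m(t')-m(t))\cdot u(t)-(\rho(t')-\rho(t))\tfrac12|u(t)|^2\Big].$$
Indeed, the difference of the two sides is $\frac12\int_{\mathbb T}\varphi\rho(t')|u(t')-u(t)|^2$. By the equations, the right side equals $\int_t^{t'}I(\tau,t)\,d\tau$, where
$$\begin{aligned}I(\tau,t)={}&\langle F(\tau),\varphi u(t)\rangle+\int_{\mathbb T}\Big[(m\otimes u)(\tau):\nabla(\varphi u(t))-(au)(\tau)\cdot\varphi u(t)\Big]\\&-\frac12\int_{\mathbb T}\Big[m(\tau)\cdot\nabla(\varphi|u(t)|^2)-a(\tau)\varphi|u(t)|^2\Big].\end{aligned}$$
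Since $m\otimes u$ and $au$ lie in $L^{r'}(Q)$, each term pairs dual Bochner spaces with finite exponents.

Take $t'=t\pm h$, divide by $h$, and let $h\to0$. The averages in $\tau$ converge strongly. The two signs give $k'\ge I(t,t)$ and $k'\le I(t,t)$ in distributions. Finally,
$$I(t,t)=\langle F,\varphi u\rangle+\tfrac12\int_{\mathbb T}\big(\rho|u|^2u\cdot\nabla\varphi-\varphi a|u|^2\big).\qquad∎$$

## 3. Approximation

Fix $N>\max\{8,d,r\}$ and $\beta=N\gamma$. For $\kappa>0$ put
$$\alpha=\kappa\rho^\beta,\qquad Z=\kappa^2|\nabla u|^{N-2}\nabla u,\qquad S^\kappa(\nabla u)=S(\nabla u)+Z.$$
Fix an integer $J>d/2+2$. For $\varepsilon\ge0$ consider
$$\begin{aligned}\partial_t\rho+\operatorname{div}m&=-\alpha\rho,\\ \partial_tm+\operatorname{div}(m\otimes u)+\nabla p&=\operatorname{div}S^\kappa(\nabla u)-\alpha m-\varepsilon(1-\Delta)^Ju.\end{aligned}\tag{3.1}$$
Along a sequence $\kappa\to0$, choose smooth data $\rho_0^\kappa>0$ and $u_0^\kappa$ with
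$$\rho_0^\kappa\to\rho_0\ \text{ in }L^\gamma,\qquad\sqrt{\rho_0^\kappa}\,u_0^\kappa\to m_0/\sqrt{\rho_0}\ \text{ in }L^2,\qquad\kappa(\rho_0^\kappa)^\beta\le1.$$
Their energies $E_0^\kappa$ tend to $E_0$. Constants $C$ are independent of $\kappa$ and $\varepsilon$. Constants $C_\kappa$ are independent of $\varepsilon$.

A *$(\kappa,\varepsilon)$-solution* is a weak solution of (3.1) with these data, with $\rho\ge0$ and $u\in L^NW^{1,N}$, that has the following three properties. First,
$$\partial_tb(\rho)+\operatorname{div}(b(\rho)u)=(b(\rho)-\rho b'(\rho))\operatorname{div}u-\alpha\rho b'(\rho),\tag{3.2}$$
with datum $b(\rho_0^\kappa)$, for all $b\in C^1$ with $|b(\lambda)|+\lambda|b'(\lambda)|\le C(1+\lambda^\gamma)$. Second, for a.e. $t$,
$$\int_{\mathbb T}E(t)+\int_0^t\!\!\int_{\mathbb T}\Big(S^\kappa:\nabla u+\tfrac12\alpha\rho|u|^2+\tfrac{\gamma}{\gamma-1}\alpha p\Big)+\varepsilon\int_0^t\|u\|_{H^J}^2\le E_0^\kappa.\tag{3.3}$$
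Third,
$$\|\alpha\|_{L^r(Q)}\le C,\qquad\|\alpha\|_{L^N(Q)}\le C_\kappa.\tag{3.4}$$

**Lemma 3.** *For $\varepsilon>0$ a $(\kappa,\varepsilon)$-solution exists.*

*Proof.* We use the usual Galerkin scheme, with $u$ a trigonometric polynomial of degree at most $n$ and projection $\Pi_n$. Given $u$, the density solves $\dot\rho=-\rho\operatorname{div}u-\kappa\rho^{\beta+1}$ along characteristics. Hence $\rho$, $1/\rho$ and $\nabla\rho$ are bounded in terms of the data and $\|u\|_{L^1C^2}$. Schauder's theorem gives a local solution of the projected momentum equation. Testing with $u$ gives (3.3) with equality, so the solution extends to $[0,T]$.

Since $H^J\subset C^2$, the density bounds are uniform in $n$, and $\partial_t\rho_n$ is bounded in $L^2L^\infty$. So a subsequence of $\rho_n$ converges uniformly.

Next, $m_n$ is bounded in $L^2H^1$ and $\partial_t\Pi_nm_n$ is bounded in $L^{N'}H^{-J}$. By the Aubin–Lions lemma $m_n$, and hence $u_n$, converges in $L^2(Q)$. By interpolation $u_n$ converges in $L^2H^{J-1}$. This suffices to pass to the limit in (3.1)–(3.3).

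For $P\in\{r,N\}$ put $j=(P-1)\beta$. Multiplying the continuity equation by $j\kappa^{P-1}\rho^{j-1}$ gives
$$\frac d{dt}\int_{\mathbb T}\alpha^{P-1}+j\int_{\mathbb T}\alpha^P=-(j-1)\int_{\mathbb T}\alpha^{P-1}\operatorname{div}u.$$
Since $\alpha(0)\le1$, Young's inequality yields $\|\alpha\|_P\le C(1+\|\operatorname{div}u\|_P)$. With (3.3) this gives (3.4). ∎

We record some properties of all $(\kappa,\varepsilon)$-solutions, $\varepsilon\ge0$. For every $L>0$ we have $\alpha\rho\le\kappa L^{\beta+1}+L^{1-\gamma}\alpha p$. With (3.3) and the Cauchy–Schwarz inequality, this gives
$$\|\alpha\rho\|_{L^1(Q)}+\|\alpha m\|_{L^1(Q)}\to0\quad\text{as }\kappa\to0,\ \text{uniformly in }\varepsilon.\tag{3.5}$$
From now on $\kappa$ is so small that the mass stays above $\frac12\int_{\mathbb T}\rho_0$. Poincaré's inequality then gives $\|u\|_{W^{1,P}}\le C(\|\nabla u\|_P+\int_{\mathbb T}\rho|u|)$ for $P\in\{r,N\}$.

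Put $e=1+\rho|u|^2+p$. By (3.3) and Korn's inequality,
$$\|e\|_{L^\infty L^1}+\|u\|_{L^rW^{1,r}}+\kappa^{2/N}\|u\|_{L^NW^{1,N}}+\kappa^{-2/N}\|Z\|_{L^{N'}(Q)}\le C.\tag{3.6}$$
By (3.4), $\rho\in L^{N\beta}(Q)$. Since $N>8$, Hölder's inequality gives
$$\|e\|_{L^2(Q)}+\|\alpha e\|_{L^2(Q)}\le C_\kappa.\tag{3.7}$$

So Lemma 2 applies with $r=N$, because then $L^2(Q)\subset Y$. Adding (3.2) with $b=p/(\gamma-1)$, we obtain
$$\partial_tE+\operatorname{div}\big((E+p)u-(S^\kappa)^\top u\big)+S^\kappa:\nabla u+\tfrac12\alpha\rho|u|^2+\tfrac{\gamma}{\gamma-1}\alpha p=-\varepsilon\big((1-\Delta)^Ju\big)\cdot u.\tag{3.8}$$
Tested with $\varphi\ge0$, the right side is at most
$$C_\varphi\,\varepsilon\|u\|_{L^2H^J}\|u\|_{L^2H^{J-1}}\le C_\varphi\,\varepsilon^{1/(2J)},\tag{3.9}$$
by Leibniz's rule and interpolation with $L^2(Q)$.

**Lemma 4.** *Every $(\kappa,0)$-solution satisfies $\|e\|_{L^s(Q)}\le C$. In case (C) also $\|m\|_Y\le C$.*

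*Proof.* The quantity $X=\int e^s$ is finite by (3.7). Put $y=1/s-1/r>0$ and $1/\omega=\vartheta+y=1/s-1/q$. By (2.1), $|m|\le e^\mu\le e^\vartheta(e^s)^y$. Hölder's inequality gives
$$\|m\|_{L^{1/y}L^\omega}\le CX^y,\qquad\|\rho|u|^2\|_{L^s(Q)}\le CX^y.\tag{3.10}$$

Let $b=(1+\rho)^{\gamma(s-1)}$. Then $b\le Ce^{s-1}$ and $b^N\le C(1+\alpha/\kappa)$. Hence
$$\|b\|_{L^{s'}(Q)}\le CX^{1/s'},\qquad\|b\|_{L^\infty L^{1/(s-1)}}\le C,\qquad\|b\|_{L^N(Q)}\le C\kappa^{-1/N}.$$
The right side $f$ of (3.2) satisfies $|f|\le Cb(|\operatorname{div}u|+\alpha)$.

Apply (2.2) with $K=\nabla\Delta^{-1}$, $\Sigma=S+Z-pI$ and $f_0=-\alpha m$. Take $\varphi=\varphi(t)\uparrow1$ with $\int_0^T|\varphi'|\le2$. Here $\operatorname{div}Kb=b-\operatorname{avg}_{\mathbb T}b$. The terms other than $\int\varphi pb$ are bounded as follows.

- The terms $p\operatorname{avg}_{\mathbb T}b$, $Z:\nabla Kb$ and $\varphi'm\cdot Kb$ contribute at most $C$. For the last one, $m$ is bounded in $L^\infty L^{q_0'}$ and $Kb$ in $L^\infty L^{q_0}$.
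- The term $S:\nabla Kb$ contributes at most $CX^{1/s'}$, since $s'\ge r$.
- The norms of $bu$ in $L^{1/(1-y)}L^{\omega'}$ and of $f$ in $L^{1/(1-y)}(Q)$ are at most $CX^{1/s'}$. Also $K$ maps $L^{1/(1-y)}$ to $L^{\omega'}$, since $\vartheta<1/d$. By (3.10), $m\cdot(Kf+[u,K]b)$ contributes at most $CX^{y+1/s'}=CX^{1/r'}$.
- In (A) and (B), $\alpha m\cdot Kb$ contributes at most $\|\alpha m\|_1\|Kb\|_\infty\le C$. In (C) it contributes at most $\|\alpha\|_r\|m\|_{L^{1/y}L^\omega}\|Kb\|_{L^rL^q}\le CX^{1/r'}$.

Since $p^s\le pb$, we obtain $X\le C(1+X^{1/s'}+X^{1/r'}+X^{sy})$. All exponents are less than one, so $X\le C$. In case (C), $L^{1/y}L^\omega=Y$. ∎

## 4. The two limits

We treat two sequences $(\rho_n,u_n)$ together, passing to subsequences freely.

- **Limit I.** Here $\kappa$ is fixed and $\varepsilon_n\to0$. We write $S,r,\rho_0$ for $S^\kappa,N,\rho_0^\kappa$, and set $Z_n=0$, $s=N'$ and $\kappa_\infty=\kappa$. Condition (1.2) still holds.
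- **Limit II.** Here $(\rho_n,u_n)$ are $(\kappa_n,0)$-solutions with $\kappa_n\to0$, and $\kappa_\infty=0$.

Limit I will produce the solutions used in Limit II.

In both limits $u_n\rightharpoonup u$ in $L^rW^{1,r}$, and $e_n$ is bounded in $L^\infty L^1\cap L^s(Q)$. Also $S_n:=S(\nabla u_n)\rightharpoonup\bar S$ in $L^{r'}$, $p_n\rightharpoonup\bar p$ in $L^s$, and $Z_n\to0$ in $L^{N'}$.

The equations give $\rho_n\to\rho$ in $C_wL^\gamma$ and $m_n\to m$ in $C_wL^{q_0'}$. If $b'$ has compact support, then $b(\rho_n)$ converges in $C_wL^P$ for all $P<\infty$.

By compact embedding, $\rho_n$ and $m_n$ converge strongly in $C([0,T];(W^{1,r})^*)$. Hence $m=\rho u$, and
$$\int\rho_n|u_n-u|^2=\int\big(m_n\cdot u_n-2m_n\cdot u+\rho_n|u|^2\big)\to0.$$
Since $\int_{\mathbb T}\rho_n|u_n-u|\le C(1+\|u(t)\|_{W^{1,r}})$, dominated convergence gives
$$\int_{\mathbb T}\rho_n|u_n-u|\,dx\to0\quad\text{in }L^r(0,T).\tag{4.1}$$

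Let $\nu_{t,x}$ be the Young measure of $(\rho_n,u_n,\nabla u_n)$, with variables $(\lambda,v,\xi)$. Write $\langle\cdot\rangle$ for its expectation, and $L^P(\nu)$ for $L^P(d\nu_{t,x}\,dx\,dt)$. Recall that equi-integrable Carathéodory functions of the sequence converge weakly to their expectations. For functions bounded below, the expectation is a lower bound for the limit.

By (4.1), $\lambda(v-u)=0$ holds $\nu$-a.e. So if $\Phi$ is continuous, $\Phi(0,\cdot)=0$, and $\Phi(\rho_n,u_n)$ is equi-integrable, then
$$\Phi(\rho_n,u_n)\rightharpoonup\langle\Phi(\lambda,u)\rangle.\tag{4.2}$$
In particular $b(\rho_n)u_n\rightharpoonup\langle b(\lambda)\rangle u$ for bounded continuous $b$.

Put $\bar a=\kappa_\infty\langle\lambda^{\beta+1}\rangle$ and $A=\gamma\kappa_\infty\langle\lambda^{\beta+\gamma}\rangle$. In Limit I both lie in $L^2(Q)$. In Limit II both are read as zero. Using (3.5) or (3.7), we obtain
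$$\partial_t\rho+\operatorname{div}m=-\bar a,\qquad\partial_tm+\operatorname{div}(m\otimes u)=\operatorname{div}(\bar S-\bar pI)-\bar au.\tag{4.3}$$

Define the fluctuations of pressure and divergence by
$$\pi=\lambda^\gamma-\bar p,\qquad\delta=\operatorname{tr}\xi-\operatorname{div}u.$$
Then $\langle\pi\rangle=\langle\delta\rangle=0$, $\pi\in L^s(\nu)$ and $\delta\in L^r(\nu)$. Define also the dissipation defect
$$\mathcal D=\langle S(\xi):\xi\rangle-\bar S:\nabla u=\big\langle(S(\xi)-S(\nabla u)):(\xi-\nabla u)\big\rangle.$$
It is nonnegative and lies in $L^1(Q)$.

## 5. Pressure fluctuations and the linear case

Let $\mathcal B$ be the span of the functions $\varphi(t,x)b(\lambda)$ with $\varphi\in C_c^\infty(Q)$ and $b\in C_c^\infty([0,\infty))$. For $P<\infty$ it is dense among the functions of $(t,x,\lambda)$ in $L^P(\nu)$. For $B\in\mathcal B$ put
$$g_n=B(t,x,\rho_n)-\langle B\rangle.$$

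**Lemma 5.** *In Limit II, $\int(S_n-p_nI):\nabla Kg_n\to0$ for every $B\in\mathcal B$ and every $K$ as in Section 2.*

*Proof.* We may take $B=\varphi b$. Put $b_n=b(\rho_n)$ and $\bar b=\langle b\rangle$. The right side $f_n$ of (3.2) converges weakly in $L^r(Q)$ to some $\bar f$, and $\partial_t\bar b+\operatorname{div}(\bar bu)=\bar f$.

Write (2.2) for the $n$-th solution and for (4.3). We claim that the right sides converge. The last integral converges because $Kb_n\to K\bar b$ uniformly.

Let $V_n=Kf_n+[u_n,K]b_n$. By Lemma 1(a), the functions
$$\frac{V_n(t)}{1+\|f_n(t)\|_r+\|u_n(t)\|_{W^{1,r}}}$$
lie in a fixed compact subset of $L^{q_0}$. Since $m_n\to m$ in $C_wL^{q_0'}$, we get $\int\varphi(m_n-m)\cdot V_n\to0$.

It remains to treat $\int\varphi m\cdot V_n$. The part $Kf_n-K\operatorname{div}(b_nu_n)$ converges weakly in $L^rL^{q_0}$ to $K\bar f-K\operatorname{div}(\bar bu)$.

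By (4.1) and the strong convergence of $\rho_n$ in $C([0,T];(W^{1,r})^*)$, we have $\int\rho|u_n-u|\to0$. So $m\otimes u_n\to m\otimes u$ in measure. As $q>q_0$, the convergence holds in $L^P(Q)$ for some $P>1$. Since $\nabla Kb_n\rightharpoonup\nabla K\bar b$ in $L^{P'}$, the claim follows.

Therefore $\int\varphi(S_n+Z_n-p_nI):\nabla K(b_n-\bar b)\to0$. Drop $Z_n$, and move $\varphi$ inside by Lemma 1(b). ∎

**Lemma 6.** *In both limits $\pi\in L^{r'}(\nu)$. Hence $c:=\langle\pi\delta\rangle$ is well defined and lies in $L^1(Q)$.*

*Proof.* In Limit I we have $s=r'$. In Limit II take $K=\nabla\Delta^{-1}$ in Lemma 5. The spatial mean of $g_n$ tends to zero uniformly in $t$, and $\int p_ng_n\to\int\langle\pi B\rangle$. Hence
$$\Big|\int\langle\pi B\rangle\Big|\le C\limsup_n\|S_n\|_{r'}\|g_n\|_r\le C\|B\|_{L^r(\nu)}.$$
By density in $L^{s'}(\nu)\subset L^r(\nu)$, this extends to all bounded measurable $B(t,x,\lambda)$. Duality gives the claim. ∎

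**Proposition 7.** *In Limit II, case (A), $c\ge0$ a.e.*

*Proof.* Fix a constant tensor $\mathbb A_0$ with $\mathbb A_0\xi:\xi\ge c_0|\xi^{\rm sym}|^2$. By scaling in (1.2), $\mathbb A(t,x)$ has this property a.e. Define matrices $L(k)$ by
$$L(k)v\cdot w=\mathbb A_0(v\otimes k):(w\otimes k).$$
Then $L(k)v\cdot v\ge\frac{c_0}2|k|^2|v|^2$.

Let $K$ have symbol $-iL(k)^{-\top}k$. By Parseval's identity,
$$\int_{\mathbb T}\mathbb A_0\nabla w:\nabla Kg=\int_{\mathbb T}g\operatorname{div}w,\qquad\|\nabla Kg\|_2\le\frac2{c_0}\|g\|_2.$$
The operator $\mathcal A=\operatorname{div}K$ has symbol $k\cdot L(k)^{-\top}k\ge0$.

Let $\varphi\in C_c^\infty(Q)$ and $B\in\mathcal B$. Apply Lemma 5 to $\varphi^2B$, and use Lemma 1(b):
$$\int\varphi^2\langle B\delta\rangle=\lim_n\Big[\int\varphi p_n\,\mathcal A(\varphi g_n)-\int\varphi(\mathbb A-\mathbb A_0)\nabla u_n:\nabla K(\varphi g_n)\Big].\tag{5.1}$$

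We use the following observation. Suppose $y_n=y(t,x,\rho_n,\nabla u_n)$ is bounded in $L^s$, with $y$ a Carathéodory function, and $h_n$ is bounded in every $L^P$, $P<\infty$. Then
$$\limsup_n\Big|\int y_nh_n\Big|\le\|y\|_{L^2(\nu)}\limsup_n\|h_n\|_2.\tag{5.2}$$
To see this, truncate $y$ at a large height. The truncated part obeys (5.2) by the Cauchy–Schwarz inequality. The remainder is uniformly small in $L^{(1+s)/2}$.

Now split
$$p_n=g_n+\big(p_n-\bar p-B(t,x,\rho_n)\big)+\big(\bar p+\langle B\rangle\big).$$
In (5.1) the first part contributes $\int\varphi g_n\,\mathcal A(\varphi g_n)\ge0$. The third part is fixed, and $\mathcal A(\varphi g_n)\rightharpoonup0$, so it contributes nothing in the limit. Apply (5.2) to the second part and to the last integral in (5.1):
$$\int\varphi^2\langle B\delta\rangle\ge-C\Big(\|\varphi(\pi-B)\|_{L^2(\nu)}+\|\varphi(\mathbb A-\mathbb A_0)\xi\|_{L^2(\nu)}\Big)\|\varphi B\|_{L^2(\nu)}.$$
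Here $C$ depends only on $c_0$ and $d$.

By Lemma 6 we may let $B\to\pi$ in $L^2(\nu)$. Concentrating $\varphi$ at Lebesgue points then gives
$$c\ge-C\,|\mathbb A-\mathbb A_0|\,\langle|\xi|^2\rangle^{1/2}\langle\pi^2\rangle^{1/2}\quad\text{a.e.}$$
Let $\mathbb A_0$ range over a countable dense set of admissible tensors. This gives $c\ge0$. ∎

## 6. Transport of the limit pressure

**Proposition 8.** *In both limits, for $H\in C^1([0,\infty))$ with $H'$ compactly supported,*
$$\partial_tH(\bar p)+\operatorname{div}(H(\bar p)u)=\big(H(\bar p)-\gamma\bar pH'(\bar p)\big)\operatorname{div}u-H'(\bar p)\big((\gamma-1)c+A\big),\tag{6.1}$$
*with datum $H(\rho_0^\gamma)$. If $c\ge0$ a.e., then $\rho_n\to\rho$ in measure, $\bar p=\rho^\gamma$ and $c=0$.*

*Proof. Step 1: the equation.* Put $y_k=\langle T_k(\lambda^\gamma)\rangle$ and $\psi_k(y)=T_k(y)-\gamma yT_k'(y)$. Pass to the limit in (3.2) with $b(\lambda)=T_k(\lambda^\gamma)$:
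$$\partial_ty_k+\operatorname{div}(y_ku)=\langle\psi_k(\lambda^\gamma)\rangle\operatorname{div}u+c_k-A_k.$$
The datum is $T_k(\rho_0^\gamma)$, and
$$c_k=\big\langle(\psi_k(\lambda^\gamma)-\psi_k(\bar p))\,\delta\big\rangle,\qquad A_k=\gamma\kappa_\infty\langle\lambda^{\beta+\gamma}T_k'(\lambda^\gamma)\rangle.$$
The functions $\psi_k$ are uniformly Lipschitz and tend pointwise to $(1-\gamma)y$. By Lemma 6 and dominated convergence, $c_k\to(1-\gamma)c$ in $L^1$. Also $A_k\to A$ in $L^1$, and $y_k\uparrow\bar p$.

The DiPerna–Lions lemma gives
$$\partial_tH(y_k)+\operatorname{div}(H(y_k)u)=\big(H(y_k)-\gamma H'(y_k)\langle\lambda^\gamma T_k'(\lambda^\gamma)\rangle\big)\operatorname{div}u+H'(y_k)(c_k-A_k).$$
By concavity, $0\le\langle\lambda^\gamma T_k'(\lambda^\gamma)\rangle\le y_k$. So the coefficient of $\operatorname{div}u$ is bounded uniformly in $k$. Letting $k\to\infty$ proves (6.1).

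*Step 2: recovering the constraint.* Assume $c\ge0$. Put $\sigma=\bar p^{1/\gamma}$, so that $\sigma\ge\rho$ by Jensen's inequality. Put $\Gamma_k(y)=T_k(y)-yT_k'(y)$. These functions are uniformly Lipschitz and vanish on $[0,k]$.

Take $H(y)=T_k((y+\iota)^{1/\gamma})$ in (6.1), integrate, and drop the term containing $c$. Hölder's inequality gives $A\ge\gamma\sigma^{\gamma-1}\bar a$, and $\bar a=0$ where $\sigma=0$. Letting $\iota\downarrow0$, we get for a.e. $t$
$$\int_{\mathbb T}T_k(\sigma(t))\le\int_{\mathbb T}T_k(\rho_0)+\int_0^t\!\!\int_{\mathbb T}\big(\Gamma_k(\sigma)\operatorname{div}u-T_k'(\sigma)\bar a\big).$$
The limit of (3.2) with $b=T_k$ gives
$$\int_{\mathbb T}\langle T_k(\lambda)\rangle(t)=\int_{\mathbb T}T_k(\rho_0)+\int_0^t\!\!\int_{\mathbb T}\big(\langle\Gamma_k(\lambda)\operatorname{tr}\xi\rangle-\kappa_\infty\langle\lambda^{\beta+1}T_k'(\lambda)\rangle\big).$$

Subtract and let $k\to\infty$. Both absorption terms tend to $\bar a$ in $L^1$, so they cancel. The remaining integrand is $\langle(\Gamma_k(\sigma)-\Gamma_k(\lambda))\operatorname{tr}\xi\rangle$. We have
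$$|\Gamma_k(\sigma)-\Gamma_k(\lambda)|\le C|\sigma-\lambda|\le C|\pi|^{1/\gamma}\in L^{r'}(\nu),$$
so its integral tends to zero by dominated convergence.

Thus $\int_{\mathbb T}(\sigma-\rho)(t)\le0$, and $\sigma=\rho$. Strict convexity of $\lambda^\gamma$ forces $\lambda=\rho$ $\nu$-a.e. All three conclusions follow. ∎

## 7. Nonlinear stresses

This section concerns Limit I, and Limit II in cases (B) and (C). In all of them $e_nu_n$ is bounded in $L^P(Q)$ for some $P>1$:

- In Limit I this follows from (3.7).
- In (B), interpolation bounds $e_n$ in $L^aL^b$ with $a>r'$ and $b>1$, while $u_n$ is bounded in $L^rL^\infty$.
- In (C), interpolation gives $a>r'$ and $b>q'$, while $u_n$ is bounded in $L^rL^q$.

From now on $E=\frac12\rho|u|^2+\bar p/(\gamma-1)$. Define the distribution
$$\Theta=\partial_tE+\operatorname{div}\big((E+\bar p)u-\bar S^\top u\big)+\bar S:\nabla u+\tfrac12\bar a|u|^2+\frac A{\gamma-1}.$$
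By (3.6), the sequence $G_n=S_n^\top(u_n-u)+Z_n^\top u_n$ is bounded in $L^1(Q)$. Let the finite measure $G$ be its weak-* limit.

Pass to the limit in (3.8), using (3.9), (4.2) and lower semicontinuity. In Limit II, drop the nonnegative terms that contain $\kappa_n$. The result is
$$\Theta+\mathcal D\le\operatorname{div}G.\tag{7.1}$$

### 7.1. The flux defect

The velocities may oscillate in time in vacuum, so we cannot assert that $G=0$. We show instead that $G$ is negligible near the fluid. Let $\bar b=\langle T_1(\lambda)\rangle$ and $\bar b_\ell(t,x)=\operatorname{avg}_{B_\ell(x)}\bar b(t)$.

**Lemma 9.** *We have $|G|(O_\ell)=o(\ell)$ as $\ell\to0$ for each of the following families of open sets:*

*(a) $O_\ell=\{(t,x):\bar b_\ell(t,x)>\iota\}$, with $\iota>0$ fixed;*

*(b) $O_\ell=\{(t,x):\int_{B_\ell(x)}\rho(t)>0\}$, provided $r>d$.*

*Proof.* Put $g[v]=(\mathcal M|\nabla v|^{r_0})^{1/r_0}$, with $r_0=1$ in (a) and $d<r_0<r$ in (b). The pointwise Poincaré and Morrey inequalities give, for a.e. $x$,
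$$\begin{aligned}\operatorname{avg}_{B_\ell(x)}|v-v(x)|&\le C\ell\,g[v](x)&&\text{in (a)},\\ \operatorname{osc}_{B_\ell(x)}v&\le C\ell\,g[v](x)&&\text{in (b)}.\end{aligned}\tag{7.2}$$

Let $w_n=T_1(\rho_n)\le\min\{2,\rho_n\}$ in (a), and $w_n=\rho_n$ in (b). With $B=B_\ell(x)$,
$$|v(x)|\int_Bw_n\le\int_Bw_n|v-v(x)|+\int_{\mathbb T}\rho_n|v|.$$
The integrals $\int_Bw_n$ converge uniformly in $(t,x)$. So on a compact subset of $O_\ell$, for large $n$,
$$|v(x)|\le C_1\ell\,g[v](x)+C_2\int_{\mathbb T}\rho_n(t)|v|.$$
Here $C_1$ is independent of $\ell$, $n$ and the compact set, and $C_2$ is independent of $n$.

Apply this to $v=u_n-u$ and to $v=u_n$. The contributions of $C_2$ to $G_n$ tend to zero in $L^1$, by (4.1) and because $Z_n\to0$ in $L^1$. By the maximal inequality and (3.6), the sequence
$$|S_n|\,g[u_n-u]+|Z_n|\,g[u_n]$$
is bounded in $L^1$. Let $\Lambda$ be its weak-* limit. Then, for every $\ell$,
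$$|G|\le C_1\ell\,\Lambda\quad\text{on }O_\ell.$$

Take any sequence $\ell_j\downarrow0$, and let $O_*=\limsup_jO_{\ell_j}$. On $\bigcup_{j\ge i}O_{\ell_j}$ we have $|G|\le C_1\ell_i\Lambda$. Hence $|G|(O_*)=0$, and
$$\ell_j^{-1}|G|(O_{\ell_j})\le C_1\Lambda(O_{\ell_j}\setminus O_*)\to0$$
by dominated convergence. ∎

### 7.2. Pressure in $L^{r'}$

**Proposition 10.** *In Limit I, and in Limit II in case (C), $c\ge0$ and $\mathcal D=0$.*

*Proof.* Here $\bar p\in L^{r'}(Q)$. Taking $H=T_k$ in (6.1) and letting $k\to\infty$ gives
$$\partial_t\bar p+\operatorname{div}(\bar pu)=-(\gamma-1)(\bar p\operatorname{div}u+c)-A.$$
By (3.7) or Lemma 4, Lemma 2 applies to (4.3) with $F=\operatorname{div}(\bar S-\bar pI)$. The two identities together give $\Theta=-c$. So (7.1) becomes
$$\mathcal D-c\le\operatorname{div}G.\tag{7.3}$$

Let $0\le\varphi\in C_c^\infty(Q)$ and $\iota>0$. Put
$$\varphi_\ell=\eta_\ell*\big(\varphi\,(\bar b_\ell-2^d\iota)_+\big).$$
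This function and its spatial gradient are continuous, so it is admissible in (7.3). Both vanish outside the set $O_{2\ell}$ of Lemma 9(a), and $|\nabla\varphi_\ell|\le C/\ell$. Hence
$$-\int c\,\varphi_\ell\le C\ell^{-1}|G|(O_{2\ell})\to0.$$
It follows that $\int c\,\varphi\,(\bar b-2^d\iota)_+\ge0$. As $\varphi$ and $\iota$ are arbitrary, $c\ge0$ a.e. on $\{\bar b>0\}$. On $\{\bar b=0\}$ we have $\lambda=0$ $\nu$-a.e., so $c=0$ there.

Proposition 8 now gives $c=0$. Testing (7.3) with functions of $t$ alone gives $\mathcal D=0$. ∎

### 7.3. The case $r>d$

Here $\bar p\operatorname{div}u$ need not be integrable, so Lemma 2 is unavailable. We use instead the gap in Jensen's inequality for the kinetic energy at scale $h$.

**Proposition 11.** *In Limit II, case (B), $c\ge\mathcal D$ a.e.*

*Proof.* Recall that $\bar a=A=0$.

*Step 1: removing $G$.* Let $R(t,x)=\operatorname{dist}(x,\operatorname{supp}\rho(t))$. Test the continuity equation, forwards and backwards from time $t$, with
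$$(t',y)\mapsto\Big(R(t,x)-\Big|\int_t^{t'}\|u\|_\infty\Big|-\operatorname{dist}(x,y)\Big)_+.$$
This shows that $|R(t',x)-R(t,x)|\le|\int_t^{t'}\|u\|_\infty|$. So $R$ is uniformly continuous. The sets of Lemma 9(b) are $O_\ell=\{R<\ell\}$.

On the open set $\{R>0\}$ we have $\rho=\bar p=0$, and so $\operatorname{div}\bar S=0$. Therefore $\operatorname{div}(\bar S^\top u)=\bar S:\nabla u$ there. Thus $\Theta$ is supported in $\{R=0\}$.

Mollify $\min\{1,(2-R/\ell)_+\}$ in $(t,x)$ at a sufficiently small scale. This gives a smooth $\chi_\ell$ with values in $[0,1]$. It equals $1$ near $\{R=0\}$, is supported in $O_{3\ell}$, and satisfies $|\nabla_x\chi_\ell|\le1/\ell$.

Test (7.1) with $\psi(t)(1-\chi_\ell)$, where $\psi\ge0$. By Lemma 9(b), the limit $\ell\to0$ gives $\mathcal D=0$ on $\{R>0\}$. Then test (7.1) with $\varphi\chi_\ell$, where $\varphi\ge0$. The terms containing $G$ again vanish in the limit, and we get
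$$\Theta+\mathcal D\le0.\tag{7.4}$$

*Step 2: the energy at scale $h$.* Write $F^h=\eta_h*F$ and $P=\bar p/(\gamma-1)$. Put $w=m^h/\rho^h$ where $\rho^h>0$, and $w=u$ elsewhere. Define
$$f_h=E^h-\tfrac12\rho^h|w|^2=\int_{\mathbb T}\eta_h(x-y)\,e_w(y)\,dy,\qquad e_w(y)=\tfrac12\rho(y)|u(y)-w(x)|^2+P(y).$$
For fixed $h$, the function $f_h$ is nonnegative and bounded.

For any first derivative $\partial$ in $t$ or $x$,
$$\partial\big(\tfrac12\rho^h|w|^2\big)=w\cdot\partial m^h-\tfrac12|w|^2\,\partial\rho^h.\tag{7.5}$$
To see this, differentiate $|m^h|^2/(2(\rho^h+\iota))$ and let $\iota\downarrow0$. Dominated convergence applies because $|w|\le\|u(t)\|_\infty\in L^r(0,T)$, $\partial\rho^h$ is bounded, and $\partial m^h\in L^{r'}L^\infty$. On $\{\rho^h=0\}$, both $\partial\rho^h$ and $\partial m^h$ vanish a.e.

By (7.5), $\nabla f_h=\int_{\mathbb T}\nabla\eta_h(x-y)e_w(y)\,dy$. Mollifying (7.4) and (4.3), and using (7.5) again, we get
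$$\partial_tf_h+u\cdot\nabla f_h\le-W_h-(\bar S:\nabla u+\mathcal D)^h,\tag{7.6}$$
where
$$W_h=\int_{\mathbb T}\nabla\eta_h(x-y)\cdot\Big[e_w(y)\big(u(y)-u(x)\big)+(\bar pI-\bar S^\top)(y)\big(u(y)-w(x)\big)\Big]dy.$$

*Step 3: bounds and pointwise limits.* Let $g=g[u]\in L^r(Q)$ be as in Lemma 9(b). The value $w(x)$ lies in the closed convex hull of $u(B_h(x))$. So (7.2) gives
$$|u(y)-u(x)|+|u(y)-w(x)|\le Ch\,g(x)\quad\text{for }y\in B_h(x).\tag{7.7}$$
Since $|\nabla\eta|\le C\eta^{3/4}$, Hölder's inequality gives
$$h\int_{\mathbb T}|\nabla\eta_h(x-y)|\,e_w(y)\,dy\le Cf_h^{3/4}\big(\operatorname{avg}_{B_h(x)}e_w\big)^{1/4}\le Cf_h^{3/4}\,\Omega,$$
where $\Omega=(\mathcal M\bar p+g^2\mathcal M\rho)^{1/4}\in L^2(Q)\subset L^{r'}(Q)$. As $\bar p\le Ce_w$, it follows that
$$|W_h|\le Cg\big(f_h^{3/4}\,\Omega+\mathcal M|\bar S|\big).\tag{7.8}$$
In particular $W_h$ and $u\cdot\nabla f_h$ are integrable for fixed $h$.

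Now let $h\to0$ at a point $(t,x)$ where $x$ is a Lebesgue point of $\bar p(t)$, $\bar S(t)$ and $\nabla u(t)$, and where $g$ and $\mathcal M\rho$ are finite. By (7.7), the kinetic part of $e_w$ contributes $O(h^2)$ to $f_h$ and to $W_h$. In the other terms of $W_h$ we may replace $\bar p(y)$ and $\bar S(y)$ by their values at $x$, with error $o(1)$. Since $\nabla\eta_h$ has mean zero, what remains is $\gamma P\operatorname{div}u^h-\bar S:\nabla u^h$. Hence, a.e.,
$$f_h\to P,\qquad W_h\to\gamma P\operatorname{div}u-\bar S:\nabla u.$$

*Step 4: renormalization.* Let $H\in C^1$ be nondecreasing, with $H'$ compactly supported. By (7.6), $\partial_tf_h$ is bounded above by an integrable function. So mollification in time justifies multiplying (7.6) by $(\gamma-1)H'((\gamma-1)f_h)$ and using the chain rule.

Where this factor is nonzero, $f_h$ is bounded uniformly in $h$. Then (7.8) supplies an integrable majorant. Letting $h\to0$ gives
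$$\partial_tH(\bar p)+\operatorname{div}(H(\bar p)u)\le\big(H(\bar p)-\gamma\bar pH'(\bar p)\big)\operatorname{div}u-(\gamma-1)H'(\bar p)\mathcal D.$$
Comparing with (6.1), we find $H'(\bar p)(c-\mathcal D)\ge0$. Taking $H=T_k$ for $k=1,2,\dots$ proves the claim. ∎

## 8. Proof of the theorem

First note that $\mathcal D=0$ implies $\bar S=S(\nabla u)$, by Minty's argument applied pointwise. Indeed, at a.e. point and for every matrix $\zeta$,
$$0\le\big\langle(S(\xi)-S(\zeta)):(\xi-\zeta)\big\rangle=(\bar S-S(\zeta)):(\nabla u-\zeta).$$
Take $\zeta=\nabla u-\tau\zeta'$, divide by $\tau$, and let $\tau\downarrow0$.

**Limit I.** Start from the solutions of Lemma 3. Propositions 10 and 8 give $\rho_n\to\rho$ in measure and $\bar S=S^\kappa(\nabla u)$. So (4.3) is (3.1) with $\varepsilon=0$. The densities converge in $L^P(Q)$ for all $P<N\beta$, so (3.2) passes to the limit. The bounds (3.3) and (3.4) pass by lower semicontinuity. Thus $(\kappa,0)$-solutions exist.

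**Limit II.** We have $c\ge0$ by Proposition 7 in case (A), by Proposition 11 in case (B), and by Proposition 10 in case (C). Proposition 8 then gives $\rho_n\to\rho$ in measure, $\bar p=\rho^\gamma$ and $c=0$.

In case (A), $\bar S=\mathbb A\nabla u$ by linearity. In cases (B) and (C), Propositions 11 and 10 give $\mathcal D=0$, so $\bar S=S(\nabla u)$. Hence (4.3) is (1.1).

The initial data are attained because $\rho_n$ and $m_n$ converge in $C_w$. The renormalized equation follows from (3.2) and the strong convergence of the density. The energy inequality follows from (3.3), using the weak $L^1$ convergence of the energy densities and $\langle S(\xi):\xi\rangle\ge\bar S:\nabla u$. ∎
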